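\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\dashint}{\mathop{\rlap{\,--}\!\int}\nolimits}
\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}

\begin{document}

\title[Solenoidal Morrey drift of arbitrary size]
{On parabolic and It\^o equations with solenoidal Morrey drift of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two-sided Gaussian bounds and Harnack's inequality for parabolic
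equations with measurable $a$ and divergence-free $b$ in the parabolic Morrey
class built on $L_1$, with no smallness assumption. We apply this to It\^o
equations and to solvability in Morrey spaces with VMO $a$ and large $b$.
\end{abstract}

\maketitle

\mysection{Introduction}

Let $d\ge2$, $\delta\in(0,1]$, and let $\bS_\delta$ denote the symmetric
$d\times d$ matrices with spectrum in $[\delta,\delta^{-1}]$. On
$\bR^{d+1}=\{z=(t,x)\}$ we take a Borel $\bS_\delta$-valued function $a$ and a
vector field $b$. We study the operators
$$
Lu=\partial_tu+D_i(a^{ij}D_ju)+b^iD_iu,\qquad
\cL u=\partial_tu+a^{ij}D_{ij}u+b^iD_iu
$$
and the It\^o equation
\begin{equation}\label{ito}
dx_s=\sqrt{2a}\,(s,x_s)\,dW_s+b(s,x_s)\,ds,\quad s\ge t,\qquad x_t=x .
\end{equation}
The natural scale-invariant restriction on the size of $b$ is the Morrey
condition
\begin{equation}\label{morrey}
r\Big(\dashint_C|b|^q\,dz\Big)^{1/q}\le K
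\quad\text{for parabolic cylinders $C$ of radius $r$}.
\end{equation}
It becomes weaker as $q$ decreases to $1$.

Kinzebulatov \cite{Ki} constructed weak solutions of \eqref{ito} with unit $a$
when $q>1$ and $K$ is small. Krylov \cite{Kr} proved the unique solvability of
$\cL u-\lambda u=f$ in Morrey spaces for such $b$ and VMO $a$; the resulting
theory of It\^o equations is presented in \cite{Kr26}. These results treat the
drift as a perturbation. In general the smallness of $K$ cannot be dropped, as
the attracting field $-Kx/|x|^2$ shows (see Example 3.8 of \cite{Kr}).

The drifts that come from incompressible fluids are not small, but they satisfy
$\Div b=0$, and one expects this to compensate for any value of $K$. The
results in this direction known to us are of two kinds.

Those of the first kind restrict every time slice $b(t,\cdot)$. Osada \cite{Os}
treated $b\in L_\infty(W^{-1}_\infty)$. The class $L_\inf(BMO^{-1})$ is due to
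Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite{SSSZ} and to Friedlander and
Vicol \cite{FV}, with Gaussian bounds in \cite{QX}. Form bounds on the slices,
which may contain an additive term depending only on $t$, are used in \cite{Zh}
and \cite{KS}. R\"ockner and Zhao \cite{RZ} proved weak solvability and
conditional uniqueness for \eqref{ito} with unit $a$ and solenoidal $b$ bounded
in $t$ with values in weak $L_d$. For distributional drifts see the recent
paper \cite{CHZ}.

The results of the second kind allow averaging in $t$, but need high
summability. For \eqref{morrey}, the Harnack inequality of Nazarov and
Ural'tseva \cite{NU} requires $q>(d+2)/2$. Albritton and Dong \cite{AD} found
the sharp Lebesgue conditions for local boundedness of solutions, and these do
not go below $q=(d+2)/2$. We know of no result, even on the continuity of
solutions, that covers \eqref{morrey} with large $K$ and $1\le q<(d+2)/2$.

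Here we settle the whole range, including $q=1$. If $\Div b=0$ and
\eqref{morrey} holds with $q=1$ and any $K$, then the fundamental solution of
$L$ satisfies Aronson's bounds \cite{Ar}, and Harnack's inequality holds
(Theorem \ref{thm1} and Corollary \ref{cor}). Our actual hypothesis is weaker
and also contains $L_\infty(BMO^{-1})$. For flows with a preferred direction
the Morrey condition with $q=1$ is necessary as well (Remark \ref{nec}). We then
show that all smooth approximations lead to the same fundamental solution and
to the same weak solution of \eqref{ito} (Theorem \ref{thm2}). Finally, for
$q\ge2$ we remove the smallness of solenoidal $b$ from the solvability theorem of
\cite{Kr}, and obtain weak existence and conditional uniqueness for \eqref{ito}
with VMO $a$ (Theorem \ref{thm3}).

As an example, let $\kappa\in(0,1)$, let $\gamma$ be any Borel function of
$(x^1,\dots,x^{d-1})$, and let $b$ be any constant multiple of
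$$
\big(0,\dots,0,\,|t-\gamma|^{-\kappa/2}|x^1|^{\kappa-1}\big).
$$
Integrating first in $t$, one sees that \eqref{morrey} holds for
$q<\min(2/\kappa,1/(1-\kappa))$ with a constant independent of $\gamma$.
Theorem \ref{thm2} applies for every $\kappa$, and Theorem \ref{thm3} applies
for $\kappa>1/2$.

The difficulty is to estimate the flux $\int\varphi\, b^iD_iw\,dz$ by the energy,
where $\varphi$ is a cut-off function and $w$ is the square or the logarithm of a
solution. For arbitrary $w$ this is impossible, because $b$ and $Dw$ may
concentrate at the same moments of time. We use that $w$ is transported by $b$,
and that $b$ becomes \emph{small} in our norm when time is slowed down and space
is left unchanged. This change of variables spoils the ellipticity constant, but
ellipticity plays no role in the flux estimate. Our main tool is parabolic
Lipschitz truncation with time regularity drawn from the equation, an idea of
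Kinnunen and Lewis \cite{KL}. The truncations are summed over all levels, as in
the Hardy space approach to compensated compactness \cite{CLMS}. Once the flux
is controlled, we follow Nash \cite{Na}, Davies \cite{Da}, and Fabes and Stroock
\cite{FS}.

Section \ref{s2} describes the class of drifts and Section \ref{s3} contains the
main results. The flux estimate is proved in Section \ref{s4}, and the three
theorems in Sections \ref{s5}--\ref{s7}.

We finish with notation. We use the metric $|z-z'|=\max(|t-t'|^{1/2},|x-x'|)$.
Its open balls $C_r(z)=(t-r^2,t+r^2)\times B_r(x)$ are called cylinders, and
$C_r=C_r(0)$. The symbol $\dashint$ denotes the mean value, and $D$ is the
gradient in $x$. For $C=I\times B$, $f_C(t)$ is the mean of $f(t,\cdot)$ over
$B$. By $\|\cdot\|_q$ we mean the norm in $L_q(\bR^{d+1})$. We set
$\Lambda=(2d)^{-1}\mathbb Z^d$, so that the balls $B_{1/2}(j)$, $j\in\Lambda$,
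cover $\bR^d$. The positive constants $N,c$ may change from line to line.

\mysection{The class of drifts}\label{s2}

For $b\in L_{1,\loc}$ define
\begin{equation}\label{norm}
[b]=\sup_C\sup_{h,v}\frac1{|C|}\Big|\int_Ch\,b^iD_iv\,dz\Big|.
\end{equation}
Here $C$ runs over all cylinders, and $h,v$ run over the Borel functions that
are Lipschitz in $x$ with constant one and such that $h=0$ outside $C$. Since $h$
can be multiplied by a sign depending on $t$, the absolute value can be moved
inside the integral in $t$.

We extend the definition to distributions of the form
\begin{equation}\label{form}
b^j=\hat b^j+D_iH^{ij},\qquad \hat b,H\in L_{1,\loc},\quad H^{ij}=-H^{ji},
\end{equation}
by reading $h\,b^iD_iv$ as $h\,\hat b^iD_iv-H^{ij}D_ihD_jv$. The quantity $[b]$ is
invariant under translations, time reversal, and the dilations
$b\to rb(r^2t,rx)$. It does not increase under mollification.

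\begin{lemma}\label{incl}
For $b$ as in \eqref{form},
$$
[b]\le\sup_{r,z}r\dashint_{C_r(z)}|\hat b|\,dz'
+\sup_C\dashint_C|H-H_C(t)|\,dz .
$$
\end{lemma}

Proof. If $C$ has radius $r$, then $|h|\le r$ in \eqref{norm}. Also
$\int A^{ij}D_ihD_jv\,dx=0$ for any constant skew-symmetric $A$, so that $H$ can
be replaced with $H-H_C(t)$. \qed

The last supremum is the mean oscillation in $x$ which is used in \cite{Kr} to
measure the leading coefficients. It is finite if $H\in L_\infty(BMO)$, but it
does not require any bound on individual time slices.

The next simple fact is the reason why the size of $b$ does not matter.

\begin{lemma}\label{slow}
For $n\ge1$ let $\tilde b(t,x)=n^{-2}b(t/n^2,x)$. Then
$[\tilde b]\le N(d)n^{-1}[b]$.
\end{lemma}

Proof. After the substitution $t\to n^2t$, the integral in \eqref{norm} for
$\tilde b$ and a cylinder of radius $r$ becomes the same integral for $b$ over
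$I\times B$, where $B$ has radius $r$ and $|I|=2r^2/n^2$. Use a partition of unity
to write $h$ as a sum of at most $Nn^d$ functions supported in balls of radius
$r/n$. Since $|h|\le r$, their Lipschitz constants are at most $Nn$. Hence the
integral does not exceed
$Nn^d\cdot n[b](r/n)^{d+2}=Nn^{-1}[b]r^{d+2}$. \qed

\mysection{Main results}\label{s3}

We call $(a,b)$ \emph{regular} if $a,b$ are infinitely differentiable and bounded
together with each derivative, and $\Div b=0$. Then $L$ has a classical
fundamental solution $\Gamma(t,x;s,y)$, $t<s$, which has integral one in each of
the variables $x$ and $y$.

\begin{theorem}\label{thm1}
Let $(a,b)$ be regular and $[b]\le K$. Then there is $N=N(d,\delta,K)$ such that,
with $\tau=s-t$,
\begin{equation}\label{gauss}
N^{-1}\tau^{-d/2}e^{-N|x-y|^2/\tau}\le\Gamma(t,x;s,y)\le
N\tau^{-d/2}e^{-|x-y|^2/(N\tau)} .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
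Under the same assumptions there are $N$ and $\alpha_0\in(0,1)$, depending only on
$d,\delta,K$, such that any classical solution of $Lu=0$ in $C_{2r}$ satisfies
$$
\osc_{C_\rho}u\le N(\rho/r)^{\alpha_0}\osc_{C_r}u,\quad\rho\le r,
$$
and, if $u\ge0$,
$$
\sup_{(r^2,2r^2)\times B_r}u\le N\inf_{(-2r^2,-r^2)\times B_r}u .
$$
\end{corollary}

\begin{remark}\label{nec}
Let $a$ be the unit matrix, let $(a,b)$ be regular, and suppose that
$e\cdot b\ge\kappa|b|$ for a unit vector $e$ and some $\kappa>0$. Then
\eqref{gauss} is \emph{equivalent} to \eqref{morrey} with $q=1$ for all $r$, and
the constants control each other. Indeed, the upper bound in \eqref{gauss} gives
for the solution of \eqref{ito}
$$
\kappa E\int_t^{t+3r^2}|b(s,x_s)|\,ds\le E\,e\cdot(x_{t+3r^2}-x)\le Nr .
$$
By the lower bound, the left-hand side is at least $cr^{-d}$ times the integral
of $|b|$ over $C_r(t+2r^2,x)$.
\end{remark}

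Next we pass to rough coefficients.

\begin{assumption}\label{as1}
The drift has the form \eqref{form} with $\Div\hat b=0$, and $[b]\le K$.
\end{assumption}

By an \emph{approximation} we mean a sequence of regular $(a_n,b_n)$, with $b_n$
built from $\hat b_n,H_n$ as in \eqref{form}, such that $\sup_n[b_n]<\infty$,
$a_n\to a$ a.e., and $(\hat b_n,H_n)\to(\hat b,H)$ in $L_{1,\loc}$. Mollification
gives an approximation with $[b_n]\le K$. (To see that the mollified drift has
bounded derivatives, take $v=x^j$ in \eqref{norm}.) The idea of defining
solutions through approximations of a solenoidal drift is due to Zhikov
\cite{Zk}, who also showed that such solutions need not be unique in general.

\begin{theorem}\label{thm2}
(i) Under Assumption \ref{as1}, the fundamental solutions $\Gamma_n$ of any
approximation converge locally uniformly in $\{t<s\}$. The limit $\Gamma$ does not
depend on the approximation and satisfies \eqref{gauss}.

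(ii) Let $a$ be the unit matrix, $\Div b=0$, and let \eqref{morrey} hold with $q=1$
for all $r$. Let $(a,b_n)$ be regular, let $b_n\to b$ in $L_{1,\loc}$, and let $b_n$
satisfy \eqref{morrey} with $q=1$ and a common constant. Then for every $(t,x)$ the
laws of the solutions of \eqref{ito} with $b_n$ in place of $b$ converge weakly.
The limit is a weak solution of \eqref{ito}. It is a Markov process with
transition density $\Gamma$, and so does not depend on the choice of $b_n$.
\end{theorem}

Following \cite{Kr}, for $p>1$ and $\beta\ge0$ let $E_{p,\beta}$ be the space with
the norm
$$
\|f\|_{E_{p,\beta}}=\sup_{r\le1,\,z}r^\beta
\Big(\dashint_{C_r(z)}|f|^p\,dz'\Big)^{1/p},
$$
and let $E^{1,2}_{p,\beta}$ consist of the functions $u$ with
$u,Du,D^2u,\partial_tu\in E_{p,\beta}$. Fix $\rho_a\in(0,1]$.

\begin{assumption}\label{as2}
We have $\Div b=0$, and \eqref{morrey} holds with $q=p\beta$ for $r\le1$. For all
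cylinders $C$ of radius at most $\rho_a$,
$$
\dashint_C|a-a_C(t)|\,dz\le\theta .
$$
\end{assumption}

\begin{theorem}\label{thm3}
For any $K<\infty$ there is $\alpha_0=\alpha_0(d,\delta,K)\in(0,1)$ with the following
property. Let $2-\alpha_0<\beta<2$, $p>1$, and $p\beta\le d+2$. Then there is
$\theta=\theta(d,\delta,K,p,\beta)>0$ such that under Assumption \ref{as2} the
following holds.

(i) There are $\lambda_0,N$, depending only on $d,\delta,K,p,\beta,\rho_a$, such that
for any $\lambda\ge\lambda_0$ and $f\in E_{p,\beta}$ the equation $\cL u-\lambda u=f$ has
a unique solution $u\in E^{1,2}_{p,\beta}$, and
\begin{equation}\label{apriori}
\big\|\,|\partial_tu|+|D^2u|+\sqrt\lambda|Du|+\lambda|u|\,\big\|_{E_{p,\beta}}
\le N\|f\|_{E_{p,\beta}} .
\end{equation}

(ii) For every $(t,x)$ equation \eqref{ito} has a weak solution such that for any
$T$ there is $N$ for which
\begin{equation}\label{kry}
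E\int_t^Tf(s,x_s)\,ds\le N\|f\|_{E_{p,\beta}}\quad\text{for all Borel }f\ge0 .
\end{equation}
All solutions with this property have the same law.
\end{theorem}

\begin{remark}
Taking $p=2/\beta$, we see that Theorem \ref{thm3} covers all $a$ which are VMO in
$x$ and all solenoidal $b$ satisfying \eqref{morrey} with some $q\ge2$ and any $K$.
For $q\le2-\alpha_0$ we do not obtain second derivatives, and we prove uniqueness
only in the sense of Theorem \ref{thm2}. Weak solutions cannot be replaced with
strong ones: for $d\ge3$ Luo and Zhao \cite{LZ} constructed a solenoidal
$b\in L_\infty(L_d)$ for which \eqref{ito} has no strong solution.
\end{remark}

\mysection{The transport equation}\label{s4}

In this section $b$ is smooth and bounded, $\Div b=0$, and $w$ is a smooth
function with bounded $Dw$. Unless stated otherwise, $N=N(d)$. Define
$$
\cN w(t,x)=\sup\Big|\rho^{-d}\int Dw(s,y)\,\psi\Big(\frac{y-x}\rho\Big)\,dy\Big|,
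$$
where the supremum is over $0<\rho\le1$, $|s-t|\le\rho^2$, and $\psi\in C_0^\infty(B_1)$
with $|\psi|,|D\psi|,|D^2\psi|\le1$. This function is bounded and lower
semicontinuous. Note that it involves a supremum, and not an average, in time.

Fix $\zeta\in C_0^\infty(B_1)$ with unit integral and put
$$
w_\rho(t,x)=\int w(t,x-\rho y)\zeta(y)\,dy,\quad\rho\ge0 .
$$
For an open $\Omega\subset\bR^{d+1}$ let $r_\Omega(z)$ be the distance from $z$ to
the complement of $\Omega$, and let $w^\Omega(z)=w_{r_\Omega(z)}(z)$.

\begin{lemma}\label{trunc}
Let $\Omega'\subset\Omega$ and $G$ be open sets, and let $r_\Omega\le1/2$. Suppose that
$\cN w\le\lambda$ at all points outside $\Omega'$ that lie within distance $1/2$ of $G$.
Then in $G$ (for every $t$ and almost every $x$)
$$
|Dw^\Omega|+|Dw^{\Omega'}|\le N\lambda,\qquad
|w^\Omega-w^{\Omega'}|\le N\lambda r_\Omega .
$$
\end{lemma}

Proof. Let $z=(t,x)\in G$, $\rho>0$, and $r_{\Omega'}(z)\le\rho\le1/2$. There is
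$z'\notin\Omega'$ with $|z-z'|\le\rho$. Both $Dw_\rho(z)$ and
$$
\partial_\rho w_\rho(z)=-\int y^iD_iw(t,x-\rho y)\zeta(y)\,dy
$$
are made of averages that, up to a constant factor, enter the definition of
$\cN w(z')$ with radius $2\rho$. Hence
$|Dw_\rho(z)|+|\partial_\rho w_\rho(z)|\le N\lambda$. If $r_{\Omega'}(z)=0$, this holds
for $\rho=0$ by continuity. The first estimate now follows from the chain rule,
since $r_\Omega$ and $r_{\Omega'}$ are Lipschitz in $x$ with constant one. The second
follows by integrating in $\rho$ from $r_{\Omega'}(z)$ to $r_\Omega(z)$. \qed

\begin{lemma}\label{whit}
Let $\Omega$ be open and of finite measure. Let $h,v$ be Borel functions that are
Lipschitz in $x$ with constant one, and let $|h|\le r_\Omega$. Then
$$
\int\Big|\int h\,b^iD_iv\,dx\Big|\,dt\le N[b]\,|\Omega| .
$$
\end{lemma}

Proof. Take a partition of unity $\eta_k$, $k\in\mathbb Z$, on $(0,\infty)$ with
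$\eta_k$ supported in $[2^{k-1},2^{k+1}]$ and $|\eta_k'|\le N2^{-k}$. For each $k$
take a partition of unity $\chi_B$ on $\bR^d$, subordinate to balls $B$ of radius
$2^{k-3}$ with bounded overlap, such that $|D\chi_B|\le N2^{-k}$. Also split $\bR$
into intervals $I$ of length $2\cdot4^{k-3}$. Then $h$ is the sum of the functions
$h\,\eta_k(r_\Omega)\chi_B1_I$. Each of them is Lipschitz in $x$ with constant $N$
and is supported in the cylinder $C=I\times B$, so it contributes at most
$N[b]|C|$. If it is not identically zero, then
$C\subset\{2^{k-2}\le r_\Omega\le2^{k+2}\}$. Therefore the sum of the measures of
these cylinders is at most $N|\Omega|$. \qed

\begin{lemma}\label{cube}
If $\rho\le1$, $z_0=(t_0,x_0)$, and $\varphi\in C_0^\infty(B_\rho(x_0))$, then
$$
\int_{t_0-\rho^2}^{t_0+\rho^2}\Big|\int\varphi\,b^iD_iw\,dx\Big|\,dt
\le N[b]\sup|D\varphi|\int_{C_{3\rho}(z_0)}\cN w\,dz .
$$
\end{lemma}

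Proof. By translation and dilation we may assume that $z_0=0$, $\rho=1$, and
$|D\varphi|\le1$. Let $f=1_{C_3}\cN w$ and
$\lambda_0=2|C_{1/2}|^{-1}\int f\,dz$. We may assume that $\lambda_0>0$. Put
$$
\lambda_k=2^k\lambda_0,\quad \Omega_k=\{f>\lambda_k\},\quad w^k=w^{\Omega_k},\quad k\ge0 .
$$
Since $|\Omega_k|<|C_{1/2}|$, we have $r_{\Omega_k}\le1/2$, and Lemma \ref{trunc} applies
with $G=C_2$. Also $w^k=w$ for large $k$, because $f$ is bounded.

By the definition of $[b]$, the contribution of $w^0$ is at most $N[b]\lambda_0$.
Take $\chi\in C_0^\infty(B_2)$ equal to one on $B_1$ and let
$h_k=\chi(w^{k+1}-w^k)1_{|t|<1}$. Then $|Dh_k|\le N\lambda_k$ and
$|h_k|\le N\lambda_kr_{\Omega_k}$. Since $\Div b=0$, for $|t|<1$
$$
\int\varphi\,b^iD_i(w^{k+1}-w^k)\,dx=-\int h_k\,b^iD_i\varphi\,dx .
$$
By Lemma \ref{whit} this term contributes at most $N[b]\lambda_k|\Omega_k|$. Finally,
$\sum_k\lambda_k|\Omega_k|\le2\int f\,dz$. \qed

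So far $w$ was arbitrary. From now on we suppose that
\begin{equation}\label{transport}
\partial_tw+b^iD_iw=\Div F+g,
\end{equation}
where $F,g$ are smooth and $w,F,g$ are bounded. Set
$$
q_0=\frac{d+3}{d+2},\qquad\omega(x)=e^{-2|x|}.
$$

\begin{lemma}\label{maxi}
There is $\kappa=\kappa(d)>0$ such that, if $[b]\le\kappa$, \eqref{transport} holds in
$\bR^{d+1}$, and $w=0$ for large $|t|$, then
\begin{align}
\|\omega\cN w\|_{q_0}&\le N\|\omega(|Dw|+|F|)\|_{q_0}+N\|\omega g\|_1,\label{max1}\\
\|\omega\cN w\|_2&\le N\|\omega(|Dw|+|F|+|g|)\|_2 .\label{max2}
\end{align}
\end{lemma}

Proof. Fix $z=(t,x)$, $\rho\le1$, an admissible $\psi$, and an index $l$. Let
$$
m(s)=\rho^{-d}\int D_lw(s,y)\psi\Big(\frac{y-x}\rho\Big)\,dy=-\int w(s,y)\varphi(y)\,dy,
$$
where $\varphi\in C_0^\infty(B_\rho(x))$, $|\varphi|\le N\rho^{-d-1}$, and
$|D\varphi|\le N\rho^{-d-2}$. By \eqref{transport},
$$
m'=\int\big(\varphi\,b^iD_iw+F^iD_i\varphi-g\varphi\big)\,dy .
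$$
On $[t-\rho^2,t+\rho^2]$ the supremum of $|m|$ is at most its mean plus the
integral of $|m'|$. Hence Lemma \ref{cube} yields
\begin{equation}\label{point}
\cN w\le N\cM(|Dw|+|F|)+N[b]\,\cM(\cN w)+Nk*|g| .
\end{equation}
Here $\cM$ is the maximal operator over centered cylinders of radius at most $3$,
and $k(z)=|z|^{-d-1}1_{|z|<1}$.

The weight $\omega$ changes by a bounded factor within distance $3$. Therefore
$\|\omega\cM f\|_q\le N\|\omega f\|_q$ for $q=q_0$ and $q=2$. The norm
$\|\omega\cN w\|_q$ is finite, so for small $[b]$ the middle term in \eqref{point} is
absorbed. It remains to use Young's inequality and the fact that
$k\in L_1\cap L_{q_0}$, which holds because $(d+1)q_0<d+2$. \qed

We can now prove the flux estimate, in which $[b]$ is arbitrary.

\begin{theorem}\label{flux}
Let $[b]\le K$, $\varepsilon>0$, and let \eqref{transport} hold in
$\Pi=[0,1]\times\bR^d$. Let $\varphi\in C_0^\infty(B_1)$ and $|D\varphi|\le1$. Then, with
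$N=N(d,K,\varepsilon)$,
\begin{multline*}
\int_0^1\Big|\int\varphi\,b^iD_iw\,dx\Big|\,dt
\le N\|\omega(|Dw|+|F|)\|_{L_{q_0}(\Pi)}\\
+\varepsilon\|\omega g\|_{L_1(\Pi)}
+\varepsilon\int\omega\big(|w(0,x)|+|w(1,x)|\big)\,dx .
\end{multline*}
\end{theorem}

Proof. If $\eta\in C_0^\infty(0,1)$, then $\eta w$ satisfies \eqref{transport} with
$\eta F$ and $\eta g+\eta'w$ in place of $F$ and $g$. Letting $\eta$ increase to
$1_{(0,1)}$ produces the last term of the estimate. So we may assume that
\eqref{transport} holds in $\bR^{d+1}$ and that $w,F,g$ vanish outside $\Pi$.

Let $\tilde w(t,x)=w(t/n^2,x)$ and
$(\tilde b,\tilde F,\tilde g)(t,x)=n^{-2}(b,F,g)(t/n^2,x)$. These functions satisfy
\eqref{transport}. The change preserves both $\|\omega g\|_1$ and the integral to be
estimated. By Lemma \ref{slow}, $[\tilde b]\le N(d)K/n$, which is less than $\kappa$
for large $n$. The function $\cN\tilde w$ vanishes unless $-1\le t\le n^2+1$. By Lemma
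\ref{cube} and H\"older's inequality, our integral is at most
$$
N(d)Kn^{-1}\int_{\bR\times B_3}\cN\tilde w\,dz
\le N(d)Kn^{-1+2/(d+3)}\|\omega\cN\tilde w\|_{q_0}.
$$
Apply \eqref{max1}. The coefficient of $\|\omega g\|_1$ is then
$N(d)Kn^{-1+2/(d+3)}$, which is less than $\varepsilon$ for a suitable
$n=n(d,K,\varepsilon)$. \qed

\mysection{Proof of Theorem \protect\ref{thm1}}\label{s5}

Here the constants depend on $d,\delta,K$. As a function of $(s,y)$, $\Gamma$
satisfies
\begin{equation}\label{forward}
\partial_tu+b^iD_iu=D_i(a^{ij}D_ju).
\end{equation}
As a function of $(t,x)$ it satisfies, after time reversal, an equation of the
same form. So whatever we prove about one pair of variables holds for the other.
Fix $\varphi\in C_0^\infty(B_1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_{1/2}$, and put
$\varphi_j=\varphi(\cdot-j)$, $j\in\Lambda$.

\begin{lemma}\label{energy}
Let $u$ be the bounded solution of \eqref{forward} with
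$u(0,\cdot)=u_0\in C_0^\infty$, and let $\psi=\psi(x)$ be Lipschitz with constant one.
Then
$$
\sup_{0\le t\le1}\int u^2e^\psi\,dx+\int_0^1\!\!\int|Du|^2e^\psi\,dxdt
\le N\int u_0^2e^\psi\,dx .
$$
\end{lemma}

Proof. For $\lambda\ge1$ let $v=e^{-\lambda t}u$. Then $w=v^2$ satisfies
\eqref{transport} with $F=aDw$ and $g=-2a^{ij}D_ivD_jv-2\lambda w$. Set
$$
A_j=\sup_{0\le t\le1}\int w\varphi_j\,dx+\int_0^1\!\!\int(|Dv|^2+\lambda w)\varphi_j\,dxdt,
\quad U_j=(0,1)\times B_{1/2}(j).
$$
Multiply \eqref{transport} by $\varphi_j$, integrate, and use Theorem \ref{flux} centered
at $j$. We get, with constants independent of $\lambda$,
\begin{equation}\label{Aj}
A_j\le N\int u_0^2\varphi_j\,dx+\sum_{l\in\Lambda}e^{-2|j-l|}
\big(N_\varepsilon\|Dw\|_{L_{q_0}(U_l)}+N\varepsilon A_l\big).
\end{equation}
By H\"older's inequality,
$\|Dw\|_{L_{q_0}(U_l)}\le2\|Dv\|_{L_2(U_l)}\|v\|_{L_m(U_l)}$, where $m=2+4/(d+1)$. The
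parabolic Sobolev inequality gives $\|v\|^2_{L_{2+4/d}(U_l)}\le NA_l$, and
$\|v\|^2_{L_2(U_l)}\le A_l/\lambda$. Since $2<m<2+4/d$, it follows that
$$
\|Dw\|_{L_{q_0}(U_l)}\le N\lambda^{-\gamma}A_l,\qquad\gamma=\gamma(d)>0 .
$$
Multiply \eqref{Aj} by $e^{\psi(j)}$ and sum over $j$. The sum
$\sum_j e^{\psi(j)}A_j$ is finite because the coefficients are regular, and
$\sum_je^{\psi(j)-2|j-l|}\le Ne^{\psi(l)}$. Choosing first $\varepsilon$ small and then
$\lambda$ large, we absorb the last sum in \eqref{Aj}. \qed

{\bf The upper bound.} By dilation and iteration, Lemma \ref{energy} gives
$$
\int u^2(t,x)e^\psi\,dx\le Ne^{N\gamma^2t}\int u_0^2e^\psi\,dx
$$
for all $t>0$ if $\psi$ has Lipschitz constant $\gamma$. Let $u_0\in L_2$ be supported
in a ball $B$. Taking $\psi=\gamma\,{\rm dist}(\cdot,B)$ and optimizing in $\gamma$, we get
\begin{equation}\label{gaff}
\|u(t,\cdot)\|_{L_2(\{{\rm dist}(\cdot,B)>R\})}\le Ne^{-cR^2/t}\|u_0\|_{L_2}.
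\end{equation}
The drift drops out of the unweighted energy identity. Hence the evolution is a
contraction in $L_2$, and Nash's inequality gives, as in \cite{Na},
\begin{equation}\label{nash}
\|\Gamma(t,x;t+\tau,\cdot)\|_{L_2}\le N\tau^{-d/4}.
\end{equation}

Let $S(\tau,R)$ be the norm of $\Gamma(t,x;t+\tau,\cdot)$ in $L_2(\bR^d\setminus B_R(x))$.
Split $\Gamma(t,x;t+\tau/2,\cdot)$ into its parts inside and outside $B_{R'}(x)$, where
$R'<R$. By \eqref{gaff} and \eqref{nash},
$$
S(\tau,R)\le S(\tau/2,R')+N\tau^{-d/4}e^{-c(R-R')^2/\tau}.
$$
Iterate this with $\tau_k=2^{-k}\tau$ and $R_k=(1+2^{-k/4})R/2$. Since the coefficients
are regular, $S(\tau_k,R/2)\to0$. Thus for $R^2\ge\tau$
$$
S(\tau,R)\le N\tau^{-d/4}\sum_{k\ge0}2^{kd/4}e^{-c2^{k/2}R^2/\tau}
\le N\tau^{-d/4}e^{-cR^2/\tau}.
$$
For $R^2<\tau$ the same bound follows from \eqref{nash}. Now write $\Gamma(t,x;s,y)$ by
the Chapman--Kolmogorov formula at the time $(t+s)/2$. Every point is at distance
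at least $|x-y|/2$ from $x$ or from $y$, so the Cauchy--Schwarz inequality gives the
upper bound in \eqref{gauss}.

{\bf The lower bound.} Let $|x|,|y|\le1$, and for $1\le\tau\le2$ put
$$
u(\tau,\cdot)=\Gamma(0,x;\tau,\cdot),\qquad u^*(\tau,\cdot)=\Gamma(\tau,\cdot\,;3,y).
$$
These functions have integral one. By the upper bound, $u\le N$, and there are $R$ and
$c_0>0$, depending only on $d,\delta,K$, such that
\begin{equation}\label{mass}
|B_R\cap\{u(\tau,\cdot)\ge c_0\}|\ge c_0,\quad 1\le\tau\le2 .
\end{equation}
For $m\ge2$ let $w=\ln(u+e^{-m})$. Then $|w|\le Nm$, and $w$ satisfies
\eqref{transport} with $F=aDw$ and $g=a^{ij}D_iwD_jw$. Let
$$
A=\sup_{j\in\Lambda}\int_1^2\!\!\int|Dw|^2\varphi_j\,dxdt<\infty .
$$
Multiplying the equation by $\varphi_j$ and using Theorem \ref{flux} with
$\varepsilon\le1$, we find that
$$
\delta A\le Nm+N_\varepsilon A^{1/2}+N\varepsilon A .
$$
Hence $A\le Nm$. The same is true for $w^*=\ln(u^*+e^{-m})$. So there is
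$\tau\in(1,2)$ at which
$$
\int_{B_R}(|Dw|^2+|Dw^*|^2)\,dx\le Nm .
$$
On the set in \eqref{mass} we have $|w|\le N$. By Poincar\'e's inequality,
$\int_{B_R}w^2\,dx\le Nm$, and therefore $|B_R\cap\{w\le-m/2\}|\le N/m$. The same
holds for $w^*$. Fix $m=m(d,\delta,K)$ so large that $w,w^*>-m/2$ on at least half of
$B_R$. On this set $u,u^*\ge e^{-m}$, whence
$$
\Gamma(0,x;3,y)=\int u(\tau,\xi)u^*(\tau,\xi)\,d\xi\ge e^{-2m}|B_R|/2 .
$$
By translation and dilation, $\Gamma(t,x;s,y)\ge c(s-t)^{-d/2}$ whenever
$3|x-y|^2\le s-t$. The usual chaining through the Chapman--Kolmogorov formula (see
\cite{FS}) turns this into the lower bound in \eqref{gauss}. \qed

{\bf Proof of Corollary \ref{cor}.} By the maximum principle, the Green function of
$L$ in $\bR\times B_R$ is at least
$$
\Gamma(t,x;s,y)-\sup\{\Gamma(\tau,\xi;s,y):t\le\tau<s,\ |\xi|=R\}.
$$
By \eqref{gauss} this is at least $c(s-t)^{-d/2}$ if $|x|,|y|\le\sqrt{s-t}\le R/N$.
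The oscillation estimate and Harnack's inequality are derived from such a bound in
the last section of \cite{FS}. That derivation uses nothing else about the operator
except the maximum principle. \qed

\mysection{Proof of Theorem \protect\ref{thm2}}\label{s6}

(i) By Theorem \ref{thm1} and Corollary \ref{cor}, the $\Gamma_n$ are locally bounded and
equicontinuous in $\{t<s\}$. Two approximations can be interlaced. So it suffices to
show that, if $\Gamma_m$ converges along one subsequence and $\Gamma_n$ along another,
then the limits coincide. The estimate \eqref{gauss} with $N=N(d,\delta,K)$ is then
inherited from the mollified coefficients.

By Lemma \ref{slow} we may assume, after changing the time scale and $\delta$, that
$[b_n]\le\kappa$ for all $n$. Take $f,f^*\in C_0^\infty((0,T)\times\bR^d)$ and set
$$
u_m(z)=\int f(z')\Gamma_m(z';z)\,dz',\qquad v_n(z)=\int\Gamma_n(z;z')f^*(z')\,dz',
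$$
where $\Gamma_n(t,x;s,y)=0$ for $s\le t$. Then $u_m=0$ for $t\le0$ and $v_n=0$ for
$t\ge T$. Integrating by parts, we get
\begin{equation}\label{dual}
\int f^*(u_m-u_n)\,dz=\int(a_n-a_m)^{ij}D_iu_mD_jv_n\,dz+\int v_n\,\check b^iD_iu_m\,dz,
\end{equation}
where $\check b=b_n-b_m$. We will show that the right-hand side tends to zero as first
$m\to\infty$ and then $n\to\infty$. We are free to pass to further subsequences. Below
the constants do not depend on $m,n,j$.

In $(-1,T+1)\times\bR^d$ we have $|u_m|+|v_n|\le Ne^{-|x|}$ by Theorem \ref{thm1}. By
Lemma \ref{energy} and Duhamel's formula, $e^{|x|/2}Du_m$ and $e^{|x|/2}Dv_n$ are bounded
in $L_2$ of this strip. We may assume that $Du_m$ converges there weakly to some $Du$.
As $m\to\infty$, the first integral on the right in \eqref{dual} tends to
$\int(a_n-a)^{ij}D_iuD_jv_n\,dz$. This tends to zero as $n\to\infty$, since
$(a_n-a)Du\to0$ in $L_2$.

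To treat the last integral, take $\eta\in C_0^\infty(-1,T+1)$ equal to one on $[0,T]$.
Take a smooth partition of unity $\chi_j=\chi(\cdot-j)$, $j\in\Lambda$, with
$\chi\in C_0^\infty(B_1)$, and a function $\chi'\in C_0^\infty(B_2)$ equal to one on $B_1$.
The integral equals $\sum_jT_j$, where
$$
T_j=\int V\check b^iD_iU\,dz,\qquad U=\chi'(\cdot-j)\eta u_m,\quad V=\chi_j\eta v_n .
$$
The functions $\eta u_m$ and $\eta v_n$ satisfy equations of the form \eqref{transport}.
Apply \eqref{max2} to them with the weight centered at $j$. Since
$\cN(\chi_jw)\le N\cN w+N\sup_{\bR\times B_1(j)}|w|$, and similarly for $\chi'$, we get
\begin{equation}\label{UV}
\|\cN U\|_2+\|\cN V\|_2\le Ne^{-|j|/2}.
\end{equation}

For $\sigma\in(0,1]$ let $\Omega_\lambda=\{\sigma^{-1}\cN U+\sigma\cN V>\lambda\}$, and let
$U^\lambda,V^\lambda$ be the truncations corresponding to $\Omega_\lambda$. Suppose that
$$
\lambda_0\ge N_0(\sigma^{-1}\|\cN U\|_2+\sigma\|\cN V\|_2),
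$$
where $N_0=N_0(d)$ is such that $r_{\Omega_{\lambda_0}}\le1/2$. Let $M=\sup\cN V$, which is
finite and independent of $m$. For $\lambda\ge\lambda_0$ we can apply Lemma \ref{trunc} to
$U$ with the bound $2\sigma\lambda$ and to $V$ with the bound $\min(2\lambda/\sigma,M)$.
Since $\Div\check b=0$,
\begin{multline*}
\int\big(V^{2\lambda}\check b^iD_iU^{2\lambda}-V^\lambda\check b^iD_iU^\lambda\big)\,dz\\
=\int(V^{2\lambda}-V^\lambda)\check b^iD_iU^{2\lambda}\,dz
-\int(U^{2\lambda}-U^\lambda)\check b^iD_iV^\lambda\,dz .
\end{multline*}
Lemma \ref{whit} and summation over $\lambda=2^k\lambda_0$, $k\ge0$, give
\begin{equation}\label{Tj}
|T_j|\le\Big|\int V^{\lambda_0}\check b^iD_iU^{\lambda_0}\,dz\Big|
+N\sum_\lambda\lambda\min(\lambda,M)|\Omega_\lambda| .
\end{equation}
The first term is at most $N\lambda_0^2$ times either of the quantities
$$
[\check b],\qquad\|\hat b_n-\hat b_m\|_{L_1(G)}+\|H_n-H_m\|_{L_1(G)},
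$$
where $G$ is a bounded set depending only on $j$ and $T$. Taking $\sigma=1$ and the
smallest admissible $\lambda_0$, we see from \eqref{UV} that $|T_j|\le Ne^{-|j|}$. Hence it
is enough to show that each $T_j$ tends to zero.

Fix $j$. We may assume that $|\{\cN U>2^k\}|$ converges as $m\to\infty$ to some $\mu_k$ for
every integer $k$. By Fatou's lemma, $\sum_k4^k\mu_k<\infty$. Let $\sigma$ and $\lambda_0$ be
powers of $2$. We have
$$
|\Omega_\lambda|\le|\{\cN U>\sigma\lambda/2\}|+|\{\sigma\cN V>\lambda/2\}| .
$$
The second term contributes at most $N\sigma^2$ to the sum in \eqref{Tj}. The first term is
at most $N(\sigma\lambda)^{-2}$. Thanks to the factor $\min(\lambda,M)$, for fixed $n$ we can
let $m\to\infty$ in its contribution by dominated convergence. It follows that
$$
\limsup_{n\to\infty}\limsup_{m\to\infty}|T_j|
\le N\sigma^2+N\sigma^{-2}\sum_{2^k\ge\sigma\lambda_0/2}4^k\mu_k .
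$$
Let $\lambda_0\to\infty$ and then $\sigma\to0$. Since $f,f^*$ are arbitrary, (i) follows.

(ii) The processes have transition densities $\Gamma_n$. By \eqref{gauss} their laws $P_n$
are tight, and by (i) they converge to the law $P$ of the Markov process with transition
density $\Gamma$. Split $(t,s)$ into dyadic pieces and cover the corresponding slabs by
cylinders. Then \eqref{gauss} and \eqref{morrey} show that under any of the laws $P_n,P$
\begin{equation}\label{occ}
E\int_t^s|b(\tau,x_\tau)|\,d\tau\le N\sqrt{s-t},
\end{equation}
and that the same holds for each $b_k$. Consequently, for $\varepsilon>0$ and $R<\infty$,
$$
E\int_t^s|b-b_k|(\tau,x_\tau)1_{|x_\tau|<R}\,d\tau
\le N\sqrt\varepsilon+N\varepsilon^{-d/2}\|b-b_k\|_{L_1((t,s)\times B_R)} .
$$
For $\phi\in C_0^\infty(\bR^d)$ the process
$\phi(x_s)-\int_t^s(\Delta\phi+b_n^iD_i\phi)(\tau,x_\tau)\,d\tau$ is a $P_n$-martingale.
Replace $b_n$ in it with the continuous function $b_k$, let $n\to\infty$, and then let
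$k\to\infty$. By the last estimate the errors tend to zero. Hence $P$ solves the martingale
problem for $\Delta+b^iD_i$, and in view of \eqref{occ} it is a weak solution of
\eqref{ito}. \qed

\mysection{Proof of Theorem \protect\ref{thm3}}\label{s7}

A dilation reduces the matter to $\rho_a=1$. We write $\|\cdot\|$ for the norm in
$E_{p,\beta}$ and put $\alpha=2-\beta$. We use two facts from \cite{Kr}, valid for
$1<\beta<2$ and $p\beta\le d+2$.

(a) (Theorem 3.5 there.) Assertion (i) holds when $b=0$ and $\theta$ is small enough.

(b) (Lemmas 2.5 and 2.8 there.) The space $E^{1,2}_{p,\beta}$ is continuously embedded in
the space of bounded functions that are $\alpha$-H\"older continuous in the parabolic
metric.

For $u\in E^{1,2}_{p,\beta}$ and $f=\cL u-\lambda u$, let $X$ be the left-hand side of
\eqref{apriori}, and let
$$
Y=\sup_{0<|z_0-z_1|\le1/8}\frac{|u(z_0)-u(z_1)|}{|z_0-z_1|^\alpha}.
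$$
The idea of making a large drift subordinate by interpolating with a H\"older norm is
taken from \cite{RZ}.

\begin{lemma}\label{inter}
We have $\|b^iD_iu\|\le N\big(\|D^2u\|^{1-1/\beta}Y^{1/\beta}+Y\big)$.
\end{lemma}

Proof. Fix a cylinder $C$ of radius $\rho\le1$. Let $h$ be the maximal function of $|D^2u|$ in
$x$ over balls of radius at most $\rho$. For $r\le\rho$, almost everywhere in $C$,
$$
|Du|\le|Du-Du_r|+|Du_r|\le Nrh+Nr^{1-\beta}Y .
$$
Taking $r=\min(\rho,(Y/h)^{1/\beta})$, we get
$|Du|\le Nh^{1-1/\beta}Y^{1/\beta}+N\rho^{1-\beta}Y$. By the maximal inequality,
$(\dashint_Ch^p\,dz)^{1/p}\le N\rho^{-\beta}\|D^2u\|$. Now apply H\"older's inequality on $C$,
with exponent $p\beta$ for $b$ and $p\beta/(\beta-1)$ for $Du$. \qed

\begin{lemma}\label{holder}
There is $\alpha_0=\alpha_0(d,\delta,K)\in(0,1)$ such that, if $\alpha<\alpha_0$, $\theta\le1$, and
$\lambda\ge N$, then
$$
Y\le N\|f\|+N\big(\theta^\gamma+e^{-c\sqrt\lambda}\big)X .
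$$
Here $N,c,\gamma>0$ depend only on $d,\delta,K,p,\beta$.
\end{lemma}

Proof. Let $|z_0-z_1|=r\le1/8$. We may assume that $z_0=0$. For $4^{-k-1}\le|t|<4^{-k}$,
$k\ge0$, let $\bar a(t)$ be the mean of $a(t,\cdot)$ over $B_{2^{-k}}$. For $|t|\ge1$ let
$\bar a$ be the unit matrix. If $\rho=2^{-l}\le1$, the part of $C_\rho$ corresponding to $k=l+i$
contributes at most $N\min(2^{id}\theta,4^{-i})$ to the mean of $|a-\bar a|$ over $C_\rho$.
Hence
\begin{equation}\label{abar}
\dashint_{C_\rho}|a-\bar a|\,dz\le N\theta^{2/(d+2)},\quad\rho\le1 .
\end{equation}

Mollify $\bar a$ and $b$, and let $\Gamma$ be the fundamental solution for the resulting regular
pair. Since $\bar a$ does not depend on $x$, the two forms of the operator coincide. If the
drift is cut off smoothly outside a time interval of length $10$, it satisfies \eqref{morrey}
with $q=1$ and constant $N(d)K$ for all radii. So \eqref{gauss} holds for $\tau\le1$, and
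Corollary \ref{cor} holds in cylinders of radius at most one. This defines $\alpha_0$. By the
Chapman--Kolmogorov formula, the upper bound in \eqref{gauss} holds for all $\tau$ with an
extra factor $e^{N\tau}$.

Let $G(z,z')=e^{-\lambda(t'-t)}\Gamma(z;z')$ for $t'>t$, and let $G=0$ otherwise. For
$\lambda\ge N$ it follows that
\begin{align*}
G(z,z')&\le N|z-z'|^{-d}e^{-c\sqrt\lambda|z-z'|},\\
|G(0,z')-G(z_1,z')|&\le Nr^{\alpha_0}|z'|^{-d-\alpha_0}e^{-c\sqrt\lambda|z'|},\quad|z'|\ge4r .
\end{align*}
For the second bound apply Corollary \ref{cor} in a cylinder of radius
$R=\min(|z'|,\lambda^{-1/2})/4$ if $r<R$, and use the first bound if $r\ge R$.

Represent the mollification of $u$ by means of $G$. Then remove the mollification, first of
$u$ and then of the coefficients. The right-hand sides converge in $L_{1,\loc}$ to
$$
g=f+(\bar a-a)^{ij}D_{ij}u .
$$
By Lemma \ref{inter} they stay bounded in $E_{p,\beta}$, so that cylinders of radius $\rho$
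about the poles contribute $O(\rho^\alpha)$ uniformly. The bounds on $G$ are also uniform, and
in the limit we obtain
\begin{multline}\label{rep}
|u(0)-u(z_1)|\le N\sum_{\rho=5r2^{-i}}\rho^2
\Big(\dashint_{C_\rho}|g|\,dz+\dashint_{C_\rho(z_1)}|g|\,dz\Big)\\
+N\sum_{\rho=4r2^i}(r/\rho)^{\alpha_0}\rho^2e^{-c\sqrt\lambda\rho}\dashint_{C_\rho}|g|\,dz,
\end{multline}
where $i$ runs over the nonnegative integers.

For any cylinder $C$ of radius $\rho\le1$, H\"older's inequality gives
$$
\rho^\beta\dashint_C|g|\,dz\le\|f\|+NX\Big(\dashint_C|a-\bar a|\,dz\Big)^{1-1/p}.
$$
The cylinders in the first sum in \eqref{rep} lie in $C_{6r}$. By \eqref{abar} and the
boundedness of $a$, the mean of $|a-\bar a|$ over them is at most
$N(\theta^{2/(d+2)}(r/\rho)^{d+2})^\nu$ for any $\nu\in(0,1]$. With $\nu=\alpha/(2d+4)$, the
first sum is at most $Nr^\alpha(\|f\|+\theta^\gamma X)$. The terms of the second sum with
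$\rho\le1$ satisfy the same bound, by \eqref{abar} and because $\alpha<\alpha_0$. For $\rho>1$
the mean of $|g|$ is at most $N(\|f\|+X)$, and these terms add up to at most
$Nr^{\alpha_0}e^{-c\sqrt\lambda}(\|f\|+X)$. \qed

{\bf Proof of (i).} By (a) and Lemma \ref{inter},
$$
X\le N\|f\|+NX^{1-1/\beta}Y^{1/\beta}+NY .
$$
Hence $X\le N\|f\|+NY$. Lemma \ref{holder} now gives \eqref{apriori} for small $\theta$ and
large $\lambda$. The estimate is uniform over the drifts $\tau b$, $\tau\in[0,1]$. By (b) and
Lemma \ref{inter}, the operator $b^iD_i$ is bounded from $E^{1,2}_{p,\beta}$ to $E_{p,\beta}$.
So solvability follows from (a) by the method of continuity.

{\bf Proof of (ii).} The mollified coefficients $a_n,b_n$ satisfy Assumption \ref{as2}. Let
$P_n$ be the laws of the corresponding solutions of \eqref{ito}. By (i), (b), and It\^o's
formula, \eqref{kry} holds under $P_n$ for $f\in C_0^\infty$, with $N$ independent of $n$ and
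of the starting point if $T-t$ is bounded.

Whenever \eqref{kry} holds for such $f$, it holds for all Borel $f\ge0$. Indeed, it extends
to lower semicontinuous $f$. Indicators of open sets of small measure have small norm, so the
occupation measure is absolutely continuous. Then one can mollify $f$ and use Fatou's lemma.

By H\"older's inequality, $\|b_n1_{[s,s+h]}\|\le Nh^\gamma$ for $h\le1$ and some $\gamma>0$. By
the Markov property, the $k$th moment of $\int_s^{s+h}|b_n(\tau,x_\tau)|\,d\tau$ under $P_n$ is
then at most $k!(Nh^\gamma)^k$. Hence the $P_n$ are tight, and any limit point $P$ satisfies
\eqref{kry}.

Observe that, if a sequence is bounded in $E_{p,\beta'}$ for some $\beta'<\beta$ and converges
in $L_{p,\loc}$, then its restrictions to any bounded set converge in $E_{p,\beta}$. This
applies to $a_n$ and $b_n$ with $\beta'=1$. Therefore we can pass to the limit in the
martingale problem as at the end of Section \ref{s6}, and $P$ is a weak solution of
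\eqref{ito}.

To prove uniqueness, put $\beta'=(\beta+2-\alpha_0)/2$ and take $\theta$ so small that (i) also
holds with $\beta'$ in place of $\beta$. Let $x_s$ be a solution satisfying \eqref{kry}. For
$f\in C_0^\infty$ and large $\lambda$, let $u\in E^{1,2}_{p,\beta'}$ solve $\cL u-\lambda u=-f$.
Its mollifications $u^{(\varepsilon)}$ converge to $u$ uniformly. By Lemma \ref{inter} and its
proof, the functions $\cL u^{(\varepsilon)}$ are bounded in $E_{p,\beta'}$ and converge to
$\cL u$ in $L_{p,\loc}$. By the above observation they converge in $E_{p,\beta}$ on bounded
sets.

Apply It\^o's formula to $e^{-\lambda s}u^{(\varepsilon)}(s,x_s)$ up to the exit time from a large
cylinder. Let $\varepsilon\to0$ using \eqref{kry}, and then enlarge the cylinder using the
boundedness of $u$. For every $s\ge t$ we obtain
$$
E\Big[\int_s^\infty e^{-\lambda\tau}f(\tau,x_\tau)\,d\tau\,\Big|\,\mathcal F_s\Big]
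=e^{-\lambda s}u(s,x_s).
$$
The function $u$ does not depend on the solution. By the uniqueness of Laplace transforms and
the continuity of paths, this identity determines the conditional law of $x_\tau$ given
$\mathcal F_s$ as a function of $x_s$. Hence it determines all finite-dimensional
distributions. \qed

\end{document}
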